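\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\renewcommand{\SS}{{\mathbb S}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Area}{Area}

\title[A Poincar\'e--Bendixson theorem for univalent maps]{A Poincar\'e--Bendixson theorem for univalent maps and the Briot and Bouquet problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37F50, 37B20, 34M35.}

\begin{document}

\begin{abstract}
We show that an orbit of an injective holomorphic map which stays in a compact part of the domain is either recurrent, or converges to an attracting or parabolic cycle. This contains P\'erez-Marco's theorem that no non-trivial orbit converges to an irrationally indifferent fixed point. It also implies that an orbit which stays in the neighborhood defining a hedgehog, and does not lie on the hedgehog, cannot even accumulate on it. The main step is an estimate of Denjoy type in which Voronoi cells play the role of disjoint intervals.
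\end{abstract}

\maketitle

\section{Introduction.}

Our main result is the following dichotomy.

\begin{theorem}\label{thm_main}
Let $V\subset\CC$ be open and let $f:V\to\CC$ be holomorphic and injective. Suppose that the positive orbit of $z_0$ is defined and contained in a compact subset of $V$.

Then either $z_0$ is recurrent, or its orbit converges to an attracting or parabolic cycle.
\end{theorem}

We call such a map \emph{univalent} and such an orbit \emph{confined}. Recurrent means that $f^{n_k}(z_0)\to z_0$ for some $n_k\to+\infty$. The set $V$ need not be connected, and $f$ need not have a fixed point.

\medskip

P\'erez-Marco solved the problem of Briot and Bouquet by proving that no non-trivial orbit converges to an irrationally indifferent fixed point (\cite{PM1}, \cite[Theorem 1]{PM3}). This is the case of Theorem \ref{thm_main} in which the limit set of the orbit is a single point. Theorem \ref{thm_main} allows an arbitrary limit set, and this gives new information even near such a fixed point.

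\begin{theorem}\label{thm_hedgehog}
Let $f(z)=e^{2\pi i\alpha}z+\cO(z^2)$, $\alpha\in\RR\setminus\QQ$, be univalent near the closure of a bounded Jordan domain $U\ni0$. Let $K$ be the connected component of $0$ in the set of points whose positive and negative iterates all stay in $\overline U$.

For every $\eps>0$ there is $\delta>0$ with the following property: if a positive or negative orbit contained in $\overline U$ has one point within $\delta$ of $K$, then all its points are within $\eps$ of $K$.

Moreover, a positive or negative orbit contained in $\overline U$ either stays at a positive distance from $K$, or lies in $K$ and is recurrent.
\end{theorem}

We call $K$ the hedgehog of $U$. It contains the invariant continua joining $0$ to $\partial U$ that were discovered in \cite{PM2}. By \cite[Theorem 4]{PM3}, an orbit outside a local hedgehog that accumulates on one of its points accumulates on all of them. This leaves open the possibility of orbits converging to the hedgehog. Theorem \ref{thm_hedgehog} says that, within $\overline U$, no orbit outside $K$ accumulates on $K$ at all. In particular, an orbit in $\overline U$ with $\liminf|f^n(z_0)|=0$ is recurrent.

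\medskip

Here are two other consequences of Theorem \ref{thm_main}. A third one, for differential equations, is Corollary \ref{cor_ode}.

\begin{corollary}\label{cor_circle}
Let $g$ be an analytic diffeomorphism of $\SS^1$ with irrational rotation number, extended univalently to a complex neighborhood of $\SS^1$. No orbit outside $\SS^1$ converges to $\SS^1$.
\end{corollary}

\begin{corollary}\label{cor_rational}
Let $R$ be a rational map which is injective on the limit set $\omega(z)$ of a point $z$, and has no critical point there. Then either some iterate of $z$ belongs to $\omega(z)$, or $\omega(z)$ is an attracting or parabolic cycle.
\end{corollary}

Local injectivity would not be enough. For $R(z)=z^2$ and $\theta=\sum_{k\geq1}2^{-k^2}$, the limit set of $e^{2\pi i\theta}$ is the infinite set $\{e^{2\pi i/2^j};\ j\geq0\}$, and the orbit never meets it.

\medskip

Theorem \ref{thm_main} is the combination of the next two statements.

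\begin{theorem}[Stability of non-recurrent orbits]\label{thm_stable}
Let $f$ be univalent, and let $z_0$ be a non-recurrent point with a confined orbit. There is a disk $D$ centered at $z_0$ on which all the positive iterates of $f$ are defined, and such that $\diam f^n(D)\to0$.
\end{theorem}

\begin{theorem}\label{thm_converge}
Let $f$ be univalent, and let $z_0$ be a non-periodic point with a confined orbit. If there is a disk $D$ as in Theorem \ref{thm_stable}, then the orbit of $z_0$ converges to an attracting or parabolic cycle.
\end{theorem}

Theorem \ref{thm_stable} is the new step. We measure the distance from $f^n(z_0)$ to a nearby point by an extremal cross-ratio with the rest of the orbit. The distortion of this quantity in one iteration is controlled by the area of a triangle inside the Voronoi cell of $f^n(z_0)$. The cells are disjoint, so the total distortion is finite. Continued fractions and quasi-invariant curves are not used.

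\medskip

We claim no originality for Theorem \ref{thm_converge}. It comes from the Snail Lemma and from the hyperbolic area method of Ye \cite{Ye1,Ye2}, in the local form developed by Prochorov, Rempe and Waterman \cite{PRW} and by Drach, Pardo-Sim\'on and U\v{c}akar \cite{DPU}. The argument is short for univalent maps, and we give it in full.

\section{Historical background on non-recurrent orbits.}

Briot and Bouquet \cite{BB} studied singular differential equations that reduce to
\begin{equation}\label{eq_BB}
x\frac{dy}{dx}=y\,(-\alpha+\varphi(x,y))\ ,\qquad \varphi(0,0)=0\ ,
\end{equation}
with $\varphi$ holomorphic. For $\alpha>0$, the problem is whether a multivalued solution other than $y=0$ can tend to $0$ with $x$. Dulac \cite{Du} found such solutions for rational $\alpha$, and left the irrational case open. Continuing the solutions once along a small circle $x=x_0e^{-2\pi it}$ defines the holonomy $f(y)=e^{2\pi i\alpha}y+\cO(y^2)$, and the problem becomes whether a non-trivial orbit of $f$ or $f^{-1}$ converges to $0$. Fatou \cite{F} and Lyubich \cite{Ly} raised the same question for domains. We refer to \cite[Section 2]{PM3} for a detailed history.

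\medskip

P\'erez-Marco's solution \cite{PM1,PM3,PM4} uses the hedgehog, and the analytic circle diffeomorphism induced by $f$ on its exterior \cite{PM2}. Quasi-invariant curves for this diffeomorphism show that $f^{q_n}$ tends to the identity uniformly on the hedgehog, where the $q_n$ are the denominators of the convergents of $\alpha$. Thus recurrence on hedgehogs, which we prove again below, is due to him in a stronger form. The same curves recently gave the unique ergodicity of non-linearizable hedgehogs \cite{PM5}. Lyubich, Radu and Tanase \cite{LRT} carried the non-convergence theorem over to dissipative semi-indifferent germs of $\CC^2$. To our knowledge, it was not known whether an orbit outside a hedgehog of a one-dimensional germ can converge to it.

\medskip

A second line of work began with Ye's proof of Sullivan's theorem by hyperbolic area \cite{Ye1}. It led to the non-existence of wandering domains with bounded orbits \cite{Ye2,PRW,DPU}. The result closest to ours is \cite[Theorem 1.3]{PRW}. For locally defined maps, it excludes confined orbits of simply connected wandering components. It also excludes confined wandering sets of positive area in the boundary of the non-escaping set, when the map is injective on their orbit. See also Lim \cite{Li} for almost everywhere recurrence on subsets of Julia sets. These results concern open sets or sets of positive area. They do not exclude a single exceptional orbit, and that is what Theorem \ref{thm_stable} makes possible.

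\medskip

The model for Theorem \ref{thm_stable} is the argument of Denjoy \cite{De} and Schwartz \cite{Sc} in one real dimension, where distortion is summed along disjoint intervals. Cross-ratio distortion is a standard tool in that setting \cite{MS}. The extremal cross-ratio that we use is the one that defines Seittenranta's metric \cite{Se}, and the relation between Voronoi cells and convex hulls through an inversion is classical \cite{Br}.

\medskip

Massera \cite{Ma} proved that a bounded solution of a real scalar periodic differential equation is asymptotic to a periodic solution. Theorem \ref{thm_main} gives the complex counterpart.

\begin{corollary}\label{cor_ode}
Let $\Omega\subset\CC$ be open, and let $v(t,y)$ be continuous on $\RR\times\Omega$, holomorphic in $y$, and $1$-periodic in $t$. Let $y(t)$, $t\geq0$, be a solution of $\dot y=v(t,y)$ that stays in a compact subset of $\Omega$. Then either $y(n_k)\to y(0)$ for some integers $n_k\to+\infty$, or $y$ is asymptotic to a periodic solution of integer period.
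\end{corollary}

This applies to \eqref{eq_BB} along the circle $|x|=|x_0|$. For irrational $\alpha$, Theorem \ref{thm_hedgehog} is more precise. Suppose that the successive determinations $y_0,y_1,\ldots$ of a solution at $x_0$ remain in $\overline U$, and that some subsequence tends to $0$. Then they come back arbitrarily close to $y_0$, and the determinations obtained by turning in the opposite direction also remain in $\overline U$.

\section{Univalent maps.}

\subsection{Notations.}

We write $B(z,r)$ for the open Euclidean disk, and $\DD=B(0,1)$. If $f:V\to\CC$ is univalent, so is $f^{-1}:f(V)\to\CC$. The limit set $\omega(z)$ of a confined orbit is a compact subset of $V$, and $f(\omega(z))=\omega(z)$. By injectivity, if $E\subset V$ and $f(E)=E$, an orbit that starts outside $E$ never enters $E$.

A point is \emph{wandering} if it has a neighborhood $D$ such that no point of $D$ returns to $D$ by iteration. This condition is the same for $f$ and $f^{-1}$, and a wandering point is recurrent for neither map.

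A cycle is \emph{parabolic} if its multiplier is a root of unity and no iterate of $f$ is the identity near it. We call a cycle \emph{non-elliptic} if it is attracting, repelling or parabolic. This notion is also the same for $f$ and $f^{-1}$.

\subsection{Classical local results.}

We use three facts from \cite[Sections 8 and 10, and Lemma 16.2]{Mi}.

\begin{itemize}
\item[(F1)] If the orbit of a non-periodic point $z$ converges to an attracting or parabolic cycle of a univalent map, then the iterates are defined on a neighborhood of $z$ and converge uniformly there to the cycle. Hence $z$ is wandering. In the parabolic case the orbit is tangent to the attracting directions, which are finite in number.
\item[(F2)] A point close enough to a non-elliptic cycle, and not on it, converges to the cycle under one of the maps $f$, $f^{-1}$, and the cycle is attracting or parabolic for that map. Hence the point is wandering.
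\item[(F3)] (Snail Lemma.) Let $\zeta$ be a fixed point of a holomorphic map $g$. If a path $\gamma:[0,+\infty)\to\CC\setminus\{\zeta\}$ converges to $\zeta$ and satisfies $g(\gamma(t))=\gamma(t+1)$, then $|g'(\zeta)|<1$ or $g'(\zeta)=1$.
\end{itemize}

\subsection{Distortion of cross-ratios.}

For $z\neq a$ and $w\neq b$ we put
$$
[z,w;a,b]=\frac{|z-w|\,|a-b|}{|z-a|\,|w-b|}\ .
$$

\begin{lemma}\label{lem_distortion}
Let $f:V\to\CC$ be univalent and let $L\subset V$ be compact. There is $A\geq1$ such that, for any distinct points $z,w,a,b\in f(L)$ with preimages $z',w',a',b'$,
$$
A^{-1}|z-w|\leq|z'-w'|\leq A|z-w|
$$
and
$$
[z,w;a,b]\leq e^{A|z-b|\,|w-a|}\ [z',w';a',b']\ .
$$
\end{lemma}

\begin{proof}
The difference quotient of $f^{-1}$ is holomorphic and does not vanish on $f(V)\times f(V)$, diagonal included. Therefore
$$
G(x,y)=\log\left|\frac{f^{-1}(x)-f^{-1}(y)}{x-y}\right|
$$
is smooth and symmetric. It is bounded on $f(L)\times f(L)$, which gives the first assertion. Using a cut-off function, take a smooth function $\tilde G$ with compact support in $\CC^2$ that equals $G$ on $f(L)\times f(L)$. Then
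\begin{align*}
\log\frac{[z',w';a',b']}{[z,w;a,b]}&=G(z,w)-G(z,a)-G(b,w)+G(b,a)\\
&=\int_0^1\!\!\int_0^1\frac{\partial^2}{\partial s\,\partial t}\,\tilde G\big(b+s(z-b),\,a+t(w-a)\big)\,ds\,dt\ .
\end{align*}
The integrand is bounded in absolute value by $\|D^2\tilde G\|_{C^0}\,|z-b|\,|w-a|$.
\end{proof}

\section{Voronoi cells and extremal cross-ratios.}\label{sec_voronoi}

There is no dynamics in this section. Let $X\subset\CC$ be a compact set of diameter $\ell>0$. For an isolated point $z$ of $X$, the set $Y=X\setminus\{z\}$ is compact, and we put $d(z)=\dist(z,Y)$.

We say that $y\in Y$ is a \emph{neighbor} of $z$ if there is $u\in\CC$, $|u|=1$, such that
\begin{equation}\label{eq_neighbor}
\Re\frac{u}{y'-z}\leq\Re\frac{u}{y-z}\qquad\text{for all }y'\in Y\ .
\end{equation}
Neighbors exist by compactness. We denote by $R(z)$ the supremum of $|y-z|$ over the neighbors $y$ of $z$. This number can be much larger than $d(z)$, but the products $d(z)R(z)$ are summable.

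\begin{lemma}\label{lem_voronoi}
The sum of $d(z)R(z)$ over the isolated points $z$ of $X$ is at most $9\pi\ell^2$.
\end{lemma}

\begin{proof}
The Voronoi cell of $z$ is the set of $x\in\CC$ such that $|x-z|<|x-y'|$ for all $y'\in Y$. The cells are convex and pairwise disjoint. Translate so that $z=0$. The cell is then
$$
\{x\in\CC\ ;\ \Re(x/y')<1/2\ \text{ for all }y'\in Y\}\ .
$$
It contains $B(0,d(z)/2)$. Let $y$ be a neighbor of $z$, and let $u$ be as in \eqref{eq_neighbor}. For $0\leq s<|y|/2$ and $y'\in Y$ we have $\Re(su/y')\leq s/|y|<1/2$, so $su$ is in the cell. By convexity, the cell contains the open triangle with vertices $\pm iu\,d(z)/2$ and $u|y|/2$.

Thus, for any choice of a neighbor $y$ of each $z$, we obtain pairwise disjoint triangles of areas $d(z)|y-z|/4$. They lie within $\ell/2$ of $X$, hence in a disk of radius $3\ell/2$. Therefore $\sum d(z)|y-z|\leq9\pi\ell^2$, and we take the supremum over the choices.
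\end{proof}

For $w\notin X$ we define the extremal cross-ratio
$$
\kappa(z,w)=\max_{a,b\in Y}\ [z,w;a,b]\ .
$$

\begin{lemma}\label{lem_extremal}
Let $d=d(z)$, and assume that $Y$ has a point at distance at least $2d$ from $z$. Let $|w-z|=td$ with $0<t\leq1/4$, and let $\kappa=\kappa(z,w)$.
\begin{enumerate}
\item We have $\frac25\,t\leq\kappa\leq\frac83\,t$.
\item If $[z,w;a,b]=\kappa$ with $a,b\in Y$, then $a$ and $b$ are distinct neighbors of $z$, and one of them is within $7d$ of $z$.
\item Let $a,b\in Y$, and suppose that one of them is at distance at least $r>0$ from $z$. If we replace it by another point of $Y$ at distance at least $r$ from $z$, then $[z,w;a,b]$ changes by at most $15\,\kappa d/r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $z=0$. For $a,b\in Y$ we have
\begin{equation}\label{eq_inverted}
[0,w;a,b]=\frac{|1/a-1/b|}{|1/w-1/b|}=|w|\,\frac{|1/a-1/b|}{|1-w/b|}\ ,
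\end{equation}
and $3/4\leq|1-w/b|\leq5/4$.

(1) From \eqref{eq_inverted} we get
\begin{equation}\label{eq_upper}
[0,w;a,b]\leq\frac83\,\frac{td}{\min(|a|,|b|)}\leq\frac83\,t\ .
\end{equation}
If $|a|=d$ and $|b|\geq2d$, then $|1/a-1/b|\geq1/(2d)$, and so $[0,w;a,b]\geq2t/5$.

(2) We have $a\neq b$ because $\kappa>0$. By (1) and \eqref{eq_upper}, $\min(|a|,|b|)\leq20d/3<7d$. Since the pair $(a,b)$ is extremal, \eqref{eq_inverted} shows that the set $Y^*=\{1/y\,;\ y\in Y\}$ is contained in both
$$
\{\xi\ ;\ |\xi-1/b|\leq|1/a-1/b|\}\quad\text{and}\quad\{\xi\ ;\ |\xi-1/a|\leq\kappa\,|\xi-1/w|\}\ .
$$
The first set is a closed disk with $1/a$ on its boundary. Since $0<\kappa\leq2/3<1$, the second set is also a closed disk, and $1/b$ is on its boundary. The tangent lines to these disks at $1/a$ and $1/b$ are supporting lines of $Y^*$. This is condition \eqref{eq_neighbor} for $a$ and for $b$.

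(3) Let $\Phi(\xi,\eta)=w(\xi-\eta)/(1-w\eta)$, so that $[0,w;a,b]=|\Phi(1/a,1/b)|$. For $|\xi|,|\eta|\leq1/d$ we have
$$
|\partial_\xi\Phi|=\frac{|w|}{|1-w\eta|}\leq3|w|\ ,\qquad|\partial_\eta\Phi|=\frac{|w|\,|1-w\xi|}{|1-w\eta|^2}\leq3|w|\ .
$$
The replacement moves one variable by at most $2/r$. Hence $\Phi$ changes by at most $6td/r$, which is at most $15\,\kappa d/r$ by (1).
\end{proof}

\section{A Denjoy Lemma in the plane.}

We prove Theorem \ref{thm_stable}. Let $z_n=f^n(z_0)$, and let
$$
X=\{z_n;\ n\geq0\}\cup\omega(z_0)
$$
be the closure of the orbit. Since $z_0\notin\omega(z_0)$, no $z_n$ belongs to $\omega(z_0)$. Therefore the points $z_n$ are distinct and isolated in $X$, and $f(X)=X\setminus\{z_0\}$.

We apply Section \ref{sec_voronoi} to $X$, writing
$$
Y_n=X\setminus\{z_n\}\ ,\quad d_n=d(z_n)\ ,\quad R_n=R(z_n)\ ,\quad\kappa_n(w)=\kappa(z_n,w)\ .
$$
For $n\geq1$ we have
\begin{equation}\label{eq_shift}
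f(Y_{n-1})=Y_n\setminus\{z_0\}\ .
\end{equation}
The disks $B(z_n,d_n/2)$ are disjoint, so $d_n\to0$.

Let $L\subset V$ be a compact neighborhood of $X$, and let $A$ be given by Lemma \ref{lem_distortion}. Put
$$
r=\min(d_0,d_1)\ ,\qquad C=\frac{30}{r^2}+\frac{9A\ell}{r}\geq9A\ .
$$
Fix $N\geq2$ such that $d_n\leq r/30$ and $B(z_n,d_n)\subset L$ for all $n\geq N$. For these $n$, the points $z_0$ and $z_1$ are at distance at least $r\geq2d_n$ from $z_n$, so Lemma \ref{lem_extremal} applies at $z_n$.

\begin{lemma}\label{lem_step}
Let $n>N$, $0<|w'-z_{n-1}|\leq d_{n-1}/(4A^2)$, and $w=f(w')$. Then $0<|w-z_n|\leq d_n/4$, and
$$
\kappa_n(w)\leq e^{Cd_nR_n}\,\kappa_{n-1}(w')\ .
$$
\end{lemma}

\begin{proof}
Since $d_n<r$, a point of $Y_n$ closest to $z_n$ is not $z_0$. By \eqref{eq_shift} its preimage is in $Y_{n-1}$, so $d_{n-1}\leq Ad_n$. Hence
$$
0<|w-z_n|\leq A|w'-z_{n-1}|\leq d_n/4\ .
$$
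In particular $|w-a|\leq\frac54|z_n-a|$ for all $a\in Y_n$. By Lemma \ref{lem_distortion} and \eqref{eq_shift}, any distinct $a,b\in Y_n\setminus\{z_0\}$ satisfy
\begin{equation}\label{eq_pullback}
[z_n,w;a,b]\leq\exp\Big(\tfrac54A\,|z_n-a|\,|z_n-b|\Big)\,\kappa_{n-1}(w')\ .
\end{equation}

Let $(a,b)$ be a pair realizing $\kappa_n(w)$. By Lemma \ref{lem_extremal}(2),
$$
|z_n-a|\,|z_n-b|\leq7d_nR_n\ .
$$
If $z_0\notin\{a,b\}$, the result follows from \eqref{eq_pullback}.

Suppose now that $z_0\in\{a,b\}$. Then $z_0$ is a neighbor of $z_n$, so $R_n\geq r$. The other point of the pair is within $7d_n<r$ of $z_n$, so it is neither $z_0$ nor $z_1$. Let $(\tilde a,\tilde b)$ be the pair obtained by replacing $z_0$ by $z_1$. By Lemma \ref{lem_extremal}(3), and since $15d_n/r\leq1/2$,
$$
[z_n,w;\tilde a,\tilde b]\geq(1-15d_n/r)\,\kappa_n(w)\geq e^{-30d_n/r}\,\kappa_n(w)\ .
$$
We can apply \eqref{eq_pullback} to the new pair, and $|z_n-\tilde a|\,|z_n-\tilde b|\leq7d_n\ell$. This gives
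$$
\log\frac{\kappa_n(w)}{\kappa_{n-1}(w')}\leq\Big(\frac{30}{r}+9A\ell\Big)d_n=Cd_nr\leq Cd_nR_n\ .\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_stable}]
Let $\sigma=9\pi\ell^2C$. Take a point $w_N$ with
$$
0<|w_N-z_N|\leq\frac{e^{-\sigma}}{28A^2}\,d_N\ .
$$
We show by induction on $n\geq N$ that $w_n=f^{n-N}(w_N)$ is defined, and that
$$
t_n=\frac{|w_n-z_n|}{d_n}
$$
satisfies $0<t_n\leq1/(4A^2)$. This is clear for $n=N$. If it holds from $N$ to $n-1$, then Lemma \ref{lem_step} applies at each of the times $N+1,\ldots,n$. Thus $w_n$ is defined, $0<t_n\leq1/4$, and by Lemma \ref{lem_voronoi}
$$
\kappa_n(w_n)\leq\exp\Big(C\sum_{j=N+1}^nd_jR_j\Big)\,\kappa_N(w_N)\leq e^\sigma\kappa_N(w_N)\ .
$$
Using Lemma \ref{lem_extremal}(1) at the times $n$ and $N$, we obtain
$$
t_n\leq\frac52\cdot\frac83\,e^\sigma t_N\leq7e^\sigma t_N\leq\frac1{4A^2}\ ,
$$
and the induction is complete.

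So all the iterates are defined on a disk centered at $z_N$, and the image of this disk by $f^{n-N}$ lies in $B(z_n,d_n)$. As $d_n\to0$, we can take for $D$ any small disk centered at $z_0$ that $f^N$ maps into this disk.
\end{proof}

\section{From stability to convergence.}

We prove Theorem \ref{thm_converge}. Let $z_n=f^n(z_0)$, and let $X$ be the closure of the orbit. Choose a bounded open set $O\supset X$ with $\overline O\subset V$. After shrinking $D$, we have $f^n(D)\subset O$ for all $n\geq0$.

Let $F$ be the interior of the set of points whose positive orbit stays in $O$. Then $f(F)\subset F$ and $z_n\in F$. Let $W_n$ be the component of $F$ containing $z_n$, so that $f(W_n)\subset W_{n+1}$.

\subsection{Periodic components.}

Assume that $W_m=W_{m+p}$ for some $m\geq0$ and $p\geq1$. The functions $f^n-z_{m+n}$ are uniformly bounded on $W_m$, and tend to $0$ on $f^m(D)$. By Vitali's theorem they tend to $0$ locally uniformly on $W_m$. Evaluating at $z_{m+p}$ gives $z_{n+p}-z_n\to0$.

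It follows that the set of accumulation points of $(z_{m+kp})_{k\geq0}$ is connected and consists of fixed points of $f^p$. No iterate of $f$ is the identity near one of these points, because no $z_n$ is periodic. So they are isolated fixed points of $f^p$, and $(z_{m+kp})$ converges to a single point $\zeta$.

Join $z_m$ to $z_{m+p}$ by a path in $W_m\setminus\{\zeta\}$. Its images by the maps $f^{kp}$ avoid $\zeta$ by injectivity, and converge uniformly to $\zeta$. We apply (F3) to $f^p$ and to the concatenation of these images. The cycle of $\zeta$ is attracting or parabolic, as required.

\subsection{Wandering components.}

It remains to show that the $W_n$ cannot be pairwise distinct. We follow \cite{Ye1,PRW,DPU}. We denote by $\rho_\Omega$ the density of the Poincar\'e metric of curvature $-1$ of an open set $\Omega$, taken on each component.

\begin{lemma}[\cite{PRW}, \cite{DPU}]\label{lem_area}
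Let $\Omega\subset\CC$ be bounded and open, let $L\subset\Omega$ be compact, and let $e_1\neq e_2$ be points of $\CC$. There is $C_1$ such that, for every finite set $P\supset\{e_1,e_2\}$,
$$
\int_{L\setminus P}\big(\rho_{\Omega\setminus P}^2-\rho_{\CC\setminus P}^2\big)\leq C_1\ .
$$
\end{lemma}

\begin{proof}
Take a smooth function $\chi\geq0$, equal to $1$ on $L$, with support in the interior of a compact set $L'\subset\Omega$. By Montel's theorem there is $s\in(0,1)$ such that every holomorphic map $\pi:\DD\to\CC\setminus\{e_1,e_2\}$ with $\pi(0)\in L'$ sends $B(0,s)$ into $\Omega$. We apply this to the universal coverings of $\CC\setminus P$. By the Schwarz Lemma,
$$
0\leq u=\log\frac{\rho_{\Omega\setminus P}}{\rho_{\CC\setminus P}}\leq\log\frac1s\qquad\text{on }L'\setminus P\ .
$$
Outside $P$ we have $\Delta u=\rho_{\Omega\setminus P}^2-\rho_{\CC\setminus P}^2\geq0$. Being bounded, $u$ extends to a subharmonic function on the interior of $L'$. So the integral to be estimated is at most $\langle\Delta u,\chi\rangle=\int u\,\Delta\chi\leq\log(1/s)\int|\Delta\chi|$.
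\end{proof}

Let $(E_k)_{k\geq1}$ be an increasing sequence of finite subsets of $\CC\setminus O$, with union dense in $\CC\setminus O$, and with $E_1=\{e_1,e_2\}$. Let $P_k$ be the set of points $z$ such that, for some $0\leq j\leq k$, we have $f^i(z)\in O$ for $0\leq i<j$, and $f^j(z)\in E_k$. The sets $P_k$ are finite, increasing, and disjoint from $F$, and
\begin{equation}\label{eq_Pk}
f(P_k\cap O)\subset P_k\ .
\end{equation}
The points whose orbit is not contained in $O$ are dense in $\CC\setminus F$. Since the iterates of $f$ are open maps, each of these points is a limit of points of $\bigcup P_k$. So $\bigcup P_k$ is dense in $\CC\setminus F$.

\begin{lemma}\label{lem_limit}
On each $W_n$, the densities $\rho_{\CC\setminus P_k}$ increase to $\rho_{W_n}$ as $k\to+\infty$.
\end{lemma}

\begin{proof}
They increase, and are at most $\rho_{W_n}$. Let $z\in W_n$, and consider universal coverings $\DD\to\CC\setminus P_k$ sending $0$ to $z$. Their derivatives at $0$ have modulus $2/\rho_{\CC\setminus P_k}(z)\geq2/\rho_{W_n}(z)$. By Montel's theorem a subsequence converges to a non-constant map $\pi$, which omits $\bigcup P_k$ by Hurwitz's theorem. The image of $\pi$ is open and connected, so it lies in $W_n$. Hence $|\pi'(0)|\leq2/\rho_{W_n}(z)$, and the result follows.
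\end{proof}

Choose $\eta>0$ such that the closed $\eta$-neighborhood of $X$ lies in $O$, and the closed $\eta$-neighborhood $L$ of $f(X)$ lies in $f(O)$. Let $C_1$ be given by Lemma \ref{lem_area} for $L$ and $\Omega=f(O)$.

Assume that the $W_n$ are pairwise distinct. Let $\pi_n:\DD\to W_n$ be universal coverings with $\pi_n(0)=z_n$. They are uniformly bounded and have disjoint images, so all their limit functions are constant. Fix $0<s<1$ and put $B_n=\pi_n(B(0,s))$. Then there is $m\geq1$ such that $B_n\subset B(z_n,\eta)$ for all $n\geq m$. Also $f(B_n)\subset B_{n+1}$ by the Schwarz Lemma.

Let $J$ be a bounded Jordan domain with $\partial J\subset B_m$. By induction on $j$ and the maximum principle, $f^j$ is defined on $\overline J$ and $f^j(\overline J)\subset B(z_{m+j},\eta)\subset O$. Hence $J\subset W_m$. Therefore every loop in $B_m$ is contractible in $W_m$, and $\pi_m$ is injective on $B(0,s)$. So the area of $B_m$ for the Poincar\'e metric of $W_m$ is $4\pi s^2/(1-s^2)$.

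Let $B=\bigcup_{n\geq m}B_n$. Then $f(B)\subset B\setminus B_m$ and $f(B)\subset L$. We write $\Area_k$ for the Poincar\'e area in $\CC\setminus P_k$, whose total mass is finite. By \eqref{eq_Pk}, $f^{-1}$ maps $f(O)\setminus P_k$ into $\CC\setminus P_k$. The Schwarz Lemma and Lemma \ref{lem_area} give
\begin{align*}
\Area_k(B)\leq\int_{f(B)}\rho_{f(O)\setminus P_k}^2&\leq\Area_k(f(B))+C_1\\
&\leq\Area_k(B)-\Area_k(B_m)+C_1\ .
\end{align*}
Thus $\Area_k(B_m)\leq C_1$ for all $k$. By Lemma \ref{lem_limit} and monotone convergence,
$$
\frac{4\pi s^2}{1-s^2}\leq C_1\ .
$$
Since $C_1$ does not depend on $s$, this is false for $s$ close to $1$. Theorem \ref{thm_converge} is proved. \qed

\section{Proof of the main Theorems.}

\subsection{The dichotomy and its corollaries.}

A non-recurrent point is not periodic, so Theorem \ref{thm_main} follows from Theorems \ref{thm_stable} and \ref{thm_converge}. Combined with (F1), it takes the following form, which we will use for both $f$ and $f^{-1}$.

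\begin{corollary}\label{cor_wandering}
A non-recurrent point with a confined orbit is wandering. On a neighborhood of this point the iterates converge uniformly to an attracting or parabolic cycle.
\end{corollary}

\begin{proof}[Proof of Corollary \ref{cor_circle}]
Such an orbit would be confined and non-recurrent. It would converge to a cycle contained in $\SS^1$, and there is none.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_rational}]
We may assume that $\omega(z)$ is not the whole sphere, and then that $\infty\notin\omega(z)$. The hypotheses make $R$ univalent on a neighborhood of $\omega(z)$. For large $n$ the orbit of $R^n(z)$ is confined in this neighborhood, and we apply Theorem \ref{thm_main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_ode}]
The time-one map is univalent on the open set $V$ of initial values whose solution exists on $[0,1]$. The solutions $t\mapsto y(n+t)$, $0\leq t\leq1$, form a relatively compact family, and their limits are solutions. So the orbit $(y(n))_{n\geq0}$ is confined in $V$. We conclude by Theorem \ref{thm_main} and continuous dependence on initial values.
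\end{proof}

\subsection{Invariant continua.}

In this subsection $f:V\to\CC$ is univalent, and $K\subset V$ is compact and connected, with $f(K)=K$. We assume that $K$ is full, that is, $\CC\setminus K$ is connected.

\begin{lemma}\label{lem_finite}
The set $K$ contains only finitely many non-elliptic cycles.
\end{lemma}

\begin{proof}
We may assume that $K$ is not a point. We use the circle map of \cite{PM2}. Let $h:\CC\setminus\overline\DD\to\CC\setminus K$ be conformal with $h(\infty)=\infty$. The maps $g=h^{-1}\circ f\circ h$ and $h^{-1}\circ f^{-1}\circ h$ are defined outside $\overline\DD$ near $\SS^1$, and their moduli tend to $1$ at $\SS^1$. By Schwarz reflection they extend across $\SS^1$ to mutually inverse maps. So $g$ is univalent on an annulus $\{1/r_1<|\zeta|<r_1\}$, and restricts to an orientation preserving analytic diffeomorphism of $\SS^1$. Put $\cA=\{1<|\zeta|<r_1\}$.

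All the periodic points of $g$ on $\SS^1$ have the same period. So they are finite in number, unless an iterate of $g$ is the identity. In either case $g$ has finitely many attracting or parabolic periodic points on $\SS^1$. At each of them take a M\"obius coordinate in which the exterior of $\overline\DD$ is a half-plane. Intersect this half-plane with a small disk centered at the point if it is attracting, and with a small sector around each attracting direction if it is parabolic. We obtain finitely many connected open sets $Q_i$ whose positive orbits stay in $\cA$.

An orbit of $g$ in $\cA$ that converges to $\SS^1$ is confined and non-recurrent. By Theorem \ref{thm_main} and (F1), it enters one of the sets $Q_i$.

Let $Z\subset K$ be a non-elliptic cycle of $f$. On the interior of $K$ the positive and negative iterates are uniformly bounded, which by Cauchy's estimates excludes non-elliptic cycles. So $Z\subset\partial K$. By (F2) there is a point $y\notin K$ that converges to $Z$ under $f$ or $f^{-1}$, with $Z$ attracting or parabolic for that map. By symmetry it is enough to count the cycles for which the map is $f$.

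For large $n$ the points $h^{-1}(f^n(y))$ form an orbit of $g$ in $\cA$ that converges to $\SS^1$. So the orbit of $y$ enters some $h(Q_i)$. By (F1), the iterates of $f$ converge to $Z$ on a non-empty open subset of $h(Q_i)$. They are uniformly bounded on the connected set $h(Q_i)$, so by Vitali's theorem they converge to $Z$ on all of it. Thus the index $i$ determines $Z$.
\end{proof}

\begin{proposition}\label{prop_continuum}
If $K$ contains an irrationally indifferent fixed point, then $K$ contains no non-elliptic cycle, and every point of $K$ is recurrent for $f$ and for $f^{-1}$.
\end{proposition}

\begin{proof}
Let $M$ be the set of points of $K$ that are non-recurrent for $f$ or belong to a non-elliptic cycle. We have $f(M)=M$, and $M$ is open in $K$ by Corollary \ref{cor_wandering} and (F2). We show that $M$ is closed.

Let $y_k\in M$ with $y_k\to y$. Each $y_k$ belongs or converges to a non-elliptic cycle in $K$. By Lemma \ref{lem_finite} we may assume that this cycle $Z$ does not depend on $k$. By (F2) there is a compact neighborhood $T$ of $Z$ such that all the points of $T\setminus Z$ are wandering. In particular $T\cap K\subset M$. Let $n_k\geq0$ be the first time at which $x_k=f^{n_k}(y_k)$ belongs to $T$.

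If $(n_k)$ has a bounded subsequence, then an iterate of $y$ is in $T\cap K$, so $y\in M$. Otherwise $n_k\to+\infty$, and we may assume that $x_k\to x\in T\cap K$. Since $f^{-1}(x_k)\notin T$, we have $x\notin Z$, so $x$ is wandering. By Corollary \ref{cor_wandering} for $f^{-1}$, the negative iterates converge uniformly near $x$ to a non-elliptic cycle $Z'\subset K$. Hence $y=\lim f^{-n_k}(x_k)$ belongs to $Z'\subset M$.

So $M$ is open and closed in $K$. It does not contain the irrationally indifferent fixed point, so it is empty. The same argument applies to $f^{-1}$.
\end{proof}

\subsection{Orbits near the hedgehog.}

For a compact set $L\subset V$, we denote by $\Lambda(L)$ the set of points whose positive and negative iterates are all defined and stay in $L$. This set is compact, and $f$ permutes its components.

\begin{proposition}\label{prop_near}
Let $K$ be a component of $\Lambda(L)$ with $f(K)=K$, and assume that $K$ contains no non-elliptic cycle. For every $\eps>0$ there is $\delta>0$ such that a positive orbit contained in $L$ with one point within $\delta$ of $K$ has all its points within $\eps$ of $K$.
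\end{proposition}

\begin{proof}
Suppose that this fails for some $\eps$. Then there are positive orbits $\Gamma_k\subset L$ and points $x_k\in\Gamma_k$ with $\dist(x_k,K)\to0$, such that each $\Gamma_k$ has a point at distance at least $\eps$ from $K$. We may assume that the closures of the $\Gamma_k$ converge, for the Hausdorff distance, to a compact set $X\subset L$. Then $f(X)\subset X$ and $X\not\subset K$.

\medskip

We first show that every $y\in X\setminus K$ is recurrent. If not, by Corollary \ref{cor_wandering} the point $y$ is wandering, and on a neighborhood $D$ of $y$ the iterates converge uniformly to a non-elliptic cycle. Neither this cycle nor the orbit of $y$ meets $K$. So, after shrinking $D$, the set $\bigcup_{n\geq0}f^n(D)$ is at a positive distance from $K$.

Take $y_k\in\Gamma_k$ with $y_k\to y$. For large $k$ the point $x_k$ is not in the positive orbit of $y_k$. Hence $y_k=f^{n_k}(x_k)$ with $n_k\geq1$, and $n_k\to+\infty$ because $y\notin K$. Passing to the limit, the negative orbit of $y$ is defined and lies in the compact set $L\cap f(L)\subset f(V)$. By Corollary \ref{cor_wandering} for $f^{-1}$, the negative iterates converge uniformly near $y$ to a non-elliptic cycle. The points $x_k=f^{-n_k}(y_k)$ approach both this cycle and $K$. So the cycle lies in $K$, which is a contradiction.

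\medskip

Thus each $y\in X\setminus K$ belongs to $\omega(y)\subset\Lambda(L)$. The compact set $X\cup K\subset\Lambda(L)$ is strictly larger than the component $K$, so it is not connected. Write it as a disjoint union of non-empty compact sets $X_0\supset K$ and $X_1$, and take disjoint compact neighborhoods $T_0$ and $T_1$ of these sets.

For large $k$ the orbit $\Gamma_k$ lies in $T_0\cup T_1$ and meets $T_1$. Moreover $f^j(x_k)\in T_0$ for $0\leq j\leq m_k$, where $m_k\to+\infty$. Let $y_k$ be the last visit of $\Gamma_k$ to $T_1$ before this stretch or, if there is none, the first visit after it. Along a subsequence the same alternative always occurs, and $y_k\to y\in X_1$.

In the first case $f^n(y)\in T_0$ for all $n\geq1$, so $y$ is not recurrent. In the second case $f^{-n}(y)\in T_0$ for all $n\geq1$, so $y$ is wandering by Corollary \ref{cor_wandering} for $f^{-1}$. Both cases contradict the recurrence of the points of $X\setminus K$.
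\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_hedgehog}]
The set $K$ is the component of $\Lambda(\overline U)$ containing $0$, so $f(K)=K$.

We check that $K$ is full. Suppose that $\Omega$ is a bounded component of $\CC\setminus K$. Both $\overline U$ and $f(\overline U)$ are closed Jordan domains containing $K$, so they contain $\overline\Omega$. The sets $f(\Omega)$ and $f^{-1}(\Omega)$ are bounded, open, connected and disjoint from $K$, and their boundaries lie in $K$. So they are again bounded components of $\CC\setminus K$. By induction $\Omega\subset\Lambda(\overline U)$. Since $K\cup\Omega$ is connected, this contradicts the definition of $K$.

By Proposition \ref{prop_continuum}, $K$ contains no non-elliptic cycle, and all its points are recurrent for $f$ and $f^{-1}$. Proposition \ref{prop_near} with $L=\overline U$ gives the first assertion for positive orbits. For negative orbits we apply it to $f^{-1}$ and $L=\overline U\cap f(\overline U)$, which give the same set $\Lambda(L)$.

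Finally, an orbit in $\overline U$ at distance zero from $K$ lies within $\eps$ of $K$ for every $\eps>0$. So it lies in $K$, and it is recurrent.
\end{proof}

\end{document}
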